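\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\rz}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\Hh}{\mathcal H}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\fin}{\hspace*{\fill}$\blacksquare$\medskip}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-commutative Davis inequality]{Davis' inequality for non-commutative martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x=(x_n)$ be a non-commutative martingale and let $m_x(\la)$ be the infimum of $\tau(1-e)$ over all projections $e$ with $\sup_n\|ex_ne\|\le\la$. Then
\[ \|x\|_{\Hh_1}\ \sim\ \int_0^\infty m_x(\la)\,d\la . \]
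For commutative martingales this is Davis' theorem. In particular, Junge's maximal norm dominates the $\Hh_1$-norm. The proof rests on a stopping time estimate which holds for arbitrary sequences of operators. The same estimate yields the Fefferman--Stein maximal characterization of the operator-valued Hardy space $\Hh_1$ on $\rz^d$.
\end{abstract}

\maketitle

{\bf Introduction:}

Classical martingale theory compares three objects: a martingale, its square function and its maximal function. For $1<p<\infty$ their $L_p$-norms are equivalent. At $p=1$ the martingale itself drops out, and what remains is the theorem of Davis \cite{Da},
\[ \Big\|\Big(\sum_n|dx_n|^2\Big)^{\frac12}\Big\|_1\ \sim\ \Big\|\sup_n|x_n|\Big\|_1 . \]
Its counterpart for harmonic functions \cite{BGS,FS} is the basis of the real variable theory of Hardy spaces. In von Neumann algebras the range $1<p<\infty$ is covered by the square function inequality of Pisier and Xu \cite{PX} and by Junge's Doob inequality \cite{J}. This paper deals with $p=1$.

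\medskip

A sequence of operators has no supremum, so one has to decide first what the right hand side means. Junge puts
\[ \Big\|\sup_n|x_n|\Big\|_p=\inf\big\{\|a\|_{2p}\|b\|_{2p}\ :\ x_n=ay_nb,\ \|y_n\|\le1\big\}. \]
Junge and Xu \cite{JX1} showed that for $p=1$ this norm is not dominated by the norm of the Hardy space $\Hh_1$. Hong, Junge and Parcet \cite{HJP} recovered that half of Davis' theorem by giving $a$ and $b$ different exponents. The other half, the estimate of the square function by a maximal function, has to my knowledge remained open, even for Junge's norm; see \cite{JX1} and the introduction of \cite{Pe}.

We will prove it for a much smaller maximal quantity. For a family $x=(x_i)$ of measurable operators and $0<p<\infty$ let
\[ m_x(\la)=\inf\Big\{\tau(1-e):\ \sup_i\|ex_ie\|\le\la\Big\},\qquad
\|x\|_{\Lambda_p}^p=\int_0^\infty p\la^{p-1}m_x(\la)\,d\la , \]
where $e$ runs through the projections. For a sequence of functions, $m_x$ is the distribution function of $\sup_i|x_i|$. It is the quantity in Cuculescu's weak type inequality \cite{Cu}, and the spaces $\Lambda_p$ are studied by Cadilhac and Ricard \cite{CR}.

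Let $N$ be a von Neumann algebra with a normal faithful tracial state $\tau$ and a filtration $(N_n)_{n\ge0}$. Following \cite{PX}, we put
\[ \|x\|_{\Hh_1}=\inf_{x=y+z}\ \Big\|\Big(\sum_n dy_n^*dy_n\Big)^{\frac12}\Big\|_1+\Big\|\Big(\sum_n dz_ndz_n^*\Big)^{\frac12}\Big\|_1 , \]
where $y$ and $z$ are martingales.

\begin{theorem}\label{davis}{\rm[{\bf Davis' inequality}]} For a martingale $x=(x_n)$ in $L_1(N)$ with $x_0=0$ the following are equivalent.
\begin{enumerate}
\item[i)] $x\in\Hh_1$.
\item[ii)] There are $a,b\in L_1(N)$ and contractions $u_n,v_n\in N$ such that $x_n=au_n+v_nb$ for all $n$.
\item[iii)] $\int_0^\infty m_x(\la)\,d\la<\infty$.
\end{enumerate}
Moreover, $\|x\|_{\Hh_1}\sim\inf(\|a\|_1+\|b\|_1)\sim\|x\|_{\Lambda_1}$ with absolute constants. In particular,
\[ \|x\|_{\Hh_1}\le c\,\Big\|\sup_n|x_n|\Big\|_1 . \]
\end{theorem}

The implication i) $\Rightarrow$ ii) is essentially contained in \cite{HJP}, and ii) $\Rightarrow$ iii) is immediate. The new part is iii) $\Rightarrow$ i). Together with \cite{PX,J} we obtain the Burkholder--Davis--Gundy equivalence $\|x\|_{\Hh_p}\sim\|x\|_{\Lambda_p}$ for all $1\le p<\infty$.

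The classical argument stops the martingale when $|x_n|$ first exceeds $\la$. It uses the tautology that this happens with probability $m_x(\la)$. For self-adjoint operators the stopping time is replaced by Cuculescu's projections
\begin{equation}\label{cuc}
q_0=1,\qquad q_n=q_{n-1}-1_{(\la,\infty)}\big(|q_{n-1}x_nq_{n-1}|\big).
\end{equation}
They satisfy $\|q_nx_nq_n\|\le\la$, and $q_n$ depends only on $x_1,\dots,x_n$. In contrast, the projection $e$ in the definition of $m_x$ is chosen with knowledge of the whole sequence, and the tautology becomes false (Remark \ref{sharp}). The usual bound $\tau(1-q_n)\le\|x_n\|_1/\la$ for martingales is of no help, because it is not integrable in $\la$. Our main tool says that the tautology survives after a logarithmic average.

\begin{theorem}\label{stop} Let $N$ be semifinite and let $x=(x_n)$ be any sequence of self-adjoint measurable operators. Then the projections \eqref{cuc} satisfy
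\[ m_x(\la)\ \le\ \sup_n\tau(1-q_n)\ \le\ 96\int_{\la/12}^\infty m_x(s)\,\frac{ds}{s} . \]
\end{theorem}

For the proof we show that each step of \eqref{cuc} decreases a certain determinant by a definite amount. Determinants are used in a similar way in the theory of least squares estimates \cite{LW}. Once Theorem \ref{stop} is available, we can follow Davis' plan. The splitting into rows and columns along Cuculescu's projections, and the $L_2$-estimate which goes with it, are adapted from Randrianantoanina \cite{Ra} and Parcet, Randrianantoanina \cite{PR}; see also \cite{JOW}.

Theorem \ref{stop} does not involve martingales, and its proof also applies to harmonic functions. Let $M$ be a semifinite von Neumann algebra, $P_t$ the Poisson kernel of $\rz^d$ and $\Hh_1(\rz^d;M)$ the sum of Mei's column and row Hardy spaces \cite{Me}.

\begin{theorem}\label{fs} A function $f\in L_1(\rz^d;L_1(M))$ belongs to $\Hh_1(\rz^d;M)$ if and only if the family $(P_t*f)_{t>0}$ belongs to $\Lambda_1$. With constants depending only on $d$,
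\[ \|f\|_{\Hh_1}\ \sim\ \big\|(P_t*f)_{t>0}\big\|_{\Lambda_1}\ \sim\ \big\|(P_t*f(\cdot+v))_{|v|<t}\big\|_{\Lambda_1} . \]
\end{theorem}

Thus a self-adjoint $f$ with $-a\le P_t*f\le a$ for all $t$ and one integrable $a$ has an atomic decomposition. All our results use a trace; we do not treat algebras of type III.

\medskip

After the preliminaries of section 1, we prove Theorem \ref{stop} in section 2, Theorem \ref{davis} in section 3 and Theorem \ref{fs} in section 4. Section 5 contains the case $0<p<1$ for regular filtrations, a convergence theorem and Garsia's representation of $BMO$.

\section{\bf Notation and preliminary results}

In this and the next section $N$ carries a normal semifinite faithful trace $\tau$. All operators are $\tau$-measurable, $\|\cdot\|$ is the operator norm and $\mu_t(a)$ denotes the singular numbers of $a$; see \cite{FK}. For projections we write $e^\perp=1-e$ and use freely that
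\[ \tau\Big(\bigvee_i e_i\Big)\le\sum_i\tau(e_i),\qquad \tau(e-e\wedge f)\le\tau(f^\perp). \]
The letter $c$ denotes constants which may change from line to line.

Suppose that $\tau$ is finite, that $a,b\in N$ are self-adjoint and that $g$ is concave and $C^1$ on an interval containing their spectra. Then we have Klein's inequality
\begin{equation}\label{klein}
\tau\big(g'(a)(a-b)\big)\le\tau(g(a))-\tau(g(b)).
\end{equation}
It follows by integrating the scalar inequality against the positive measure $\nu$ with $\tau(h_1(a)h_2(b))=\int h_1(s)h_2(t)\,d\nu$.

For a projection $r$ and $a,b\in L_1(N)$ with $rar$, $rbr$ bounded, let $[a,b]_r=\tau(rar\,rbr)$. If $r'\le r$ and $\|rar\|,\|rbr\|\le\la$, then
\begin{equation}\label{comp}
\big|[a,b]_r-[a,b]_{r'}\big|=\big|\tau((r-r')arbr)+\tau(r'a(r-r')br')\big|\le2\la^2\tau(r-r').
\end{equation}
Let $(r^j)_{j\in\zz}$ be increasing projections with $\|r^jar^j\|,\|r^jbr^j\|\le C2^j$. Then $|[a,b]_{r^j}|\le C2^j\|a\|_1$ tends to $0$ as $j\to-\infty$, and summing \eqref{comp} gives
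\begin{equation}\label{comp2}
\big|[a,b]_{r^k}\big|\le8C^2\sum_{j<k}4^j\,\tau(1-r^j).
\end{equation}
For self-adjoint $a$ we will also use the identity
\begin{equation}\label{split}
rar-r'ar'=v+v^*,\qquad v=\tfrac12(r+r')a(r-r').
\end{equation}

For a family $x=(x_i)$ we define
\begin{align*}
\|x\|_{r,s}&=\inf\{\|a\|_r\|b\|_s:\ x_i=ay_ib\},\\
\|x\|_{*}&=\inf\{\|a\|_1+\|b\|_1:\ x_i=au_i+v_ib\},
\end{align*}
where $y_i,u_i,v_i$ are contractions in $N$. Junge's norm is $\|x\|_{2p,2p}$. If $-a\le x_i\le a$ for all $i$, then $\|x\|_{2,2}\le\tau(a)$. By polar decomposition we may allow $a$ to be a row, $b$ a column and $y_i$ a contractive matrix over $N$. In particular, for contractions $y_j$,
\begin{equation}\label{sum}
\sum_ja_jy_jb_j=\Big(\sum_ja_ja_j^*\Big)^{\frac12}\,y\,\Big(\sum_jb_j^*b_j\Big)^{\frac12}\qquad\mbox{with }\|y\|\le1 .
\end{equation}
Hence $\|\cdot\|_{r,s}$ and $\|\cdot\|_*$ are quasi-norms. So is $\|\cdot\|_{\Lambda_p}$, because $m_{x+y}(2\la)\le m_x(\la)+m_y(\la)$. Taking adjoints does not change $m_x$ or $\|x\|_*$. We may therefore always pass to real and imaginary parts.

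\begin{lemma}\label{easy} Let $0<r,s<\infty$ and $\frac1p=\frac1r+\frac1s$. Then $\|x\|_{\Lambda_p}\le2^{1/p}\|x\|_{r,s}$. If $p=1$, then
\[ \|x\|_{\Lambda_1}\le2\|x\|_*\le4\|x\|_{r,s}. \]
\end{lemma}

\pf Let $x_i=ay_ib$. The projection $e=1_{[0,\mu_t(a)]}(|a^*|)\wedge1_{[0,\mu_t(b)]}(|b|)$ shows that $m_x(\mu_t(a)\mu_t(b))\le2t$. Thus $m_x(\la)\le2|\{t:\mu_t(a)\mu_t(b)>\la\}|$, and H\"older's inequality gives the first assertion. Similarly, $x_i=au_i+v_ib$ implies
\[ m_x(2\la)\le\tau(1_{(\la,\infty)}(|a|))+\tau(1_{(\la,\infty)}(|b|)), \]
so that $\|x\|_{\Lambda_1}\le2\|x\|_*$. For the last inequality we may assume $x_i=a^{1/r}y_ib^{1/s}$ with $a,b$ positive of trace one. The function $\zeta\mapsto a^\zeta y_ib^{1-\zeta}\in L_1(N)$ is bounded and continuous on the strip $0\le{\rm Re}\,\zeta\le1$ and analytic inside. Let $\omega_0,\omega_1$ be the parts of the harmonic measure of the point $1/r$ on the two boundary lines. Then
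\[ x_i=a\int a^{\sqrt{-1}\,t}\,y_i\,b^{-\sqrt{-1}\,t}\,d\omega_1(t)+\int a^{\sqrt{-1}\,t}\,y_i\,b^{-\sqrt{-1}\,t}\,d\omega_0(t)\ b , \]
and both integrals are contractions.\fin

\section{\bf Cuculescu's projections as stopping times}

We first replace the projections in the definition of $m_x$ by a single majorant. Such a passage also occurs in the non-commutative Marcinkiewicz theorem \cite{JX2,CR}. Here we can be wasteful, because only the logarithm of the majorant matters.

\begin{lemma}\label{major} Let $x=(x_i)$ be a family of self-adjoint operators and $\la>0$. If the integral below is finite, there is an operator $A\ge0$ with support of finite trace such that $-\la(1+A)\le x_i\le\la(1+A)$ for all $i$ and
\[ \tau(\log(1+A))\le12\int_{\la/4}^\infty m_x(s)\,\frac{ds}s . \]
\end{lemma}

\pf For $j\ge0$ let $m_j=m_x(2^{j-1}\la)$. If $m_j>0$, let $t_j$ be the integer power of $2$ with $m_j<t_j\le2m_j$, and choose a projection $f_j$ with $\tau(f_j^\perp)\le t_j$ and $\|f_jx_if_j\|\le2^{j-1}\la$. For indices with the same $t_j$ we take the same projection, namely the one chosen for the smallest of them. If $m_j=0$, then $\|x_i\|\le2^{j-1}\la$ by convergence in measure, and we take $f_j=1$. The projections $e_j=\bigwedge_{l\ge j}f_l$ increase to $1$ and satisfy $\tau(e_j^\perp)\le4m_j$.

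Put $h_0=e_0$, $h_j=e_j-e_{j-1}$ and $1+A=\sum_j8^jh_j$. We have $\|h_jx_ih_l\|\le2^{j+l-1}\la$. For a vector $\xi$ in the range of some $e_n$ the Cauchy--Schwarz inequality yields
\[ |\langle x_i\xi,\xi\rangle|\le\frac\la2\Big(\sum_j2^j\|h_j\xi\|\Big)^2\le\la\sum_j8^j\|h_j\xi\|^2 . \]
Thus $\pm e_nx_ie_n\le\la(1+A)$, and we pass to the limit in measure. Finally,
\[ \tau(\log(1+A))=\log8\sum_{j\ge0}\tau(e_j^\perp)\le12\log2\sum_{j\ge0}m_j\le12\int_{\la/4}^\infty m_x(s)\frac{ds}s . \]
\fin

For such an $A$ and a projection $q$ we define
\[ \Phi_A(q)=\tau(\log(1+qAq))=\tau\big(\log(1+A^{\frac12}qA^{\frac12})\big). \]
This is finite, non-negative and increasing in $q$. The next lemma is the central step of the paper.

\begin{lemma}\label{key} Let $X=qXq$ be self-adjoint with $-\la q(1+A)q\le X\le\la q(1+A)q$, and let $\pi=1_{(3\la,\infty)}(|X|)$. Then
\[ \tau(\pi)\le8\big(\Phi_A(q)-\Phi_A(q-\pi)\big). \]
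\end{lemma}

\pf Passing to $qNq$ and $qAq$, we may assume $q=1$. Let $B=1+A$ and $T=\pi B^{-1}\pi$, so that $0\le T\le\pi$. We first show
\begin{equation}\label{drop}
\tau(\pi-T)\le\Phi_A(1)-\Phi_A(\pi^\perp).
\end{equation}
If $A$ is bounded, apply \eqref{klein} in the corner given by the support of $A$, with $g(t)=\log(1+t)$, $a=A$ and $b=A^{\frac12}\pi^\perp A^{\frac12}$. The left hand side of \eqref{klein} is $\tau(\pi A(1+A)^{-1}\pi)=\tau(\pi-T)$, as required. In general we apply this to $\min(A,n)$ and use monotone convergence in each of the three terms.

Now let $r=1_{[3/4,1]}(T)\le\pi$. Then $\tau(\pi-r)\le4\tau(\pi-T)$. Write $\pi=\pi_++\pi_-$ according to the sign of $X$. We claim that $h=r\wedge\pi_+$ is zero. Let $T^{-1}$ be the inverse of $T$ on the range of $r$, and put $z=B^{-1}T^{-1}h\in N$. Then
\[ \pi z=h,\qquad z^*z\le z^*Bz=hT^{-1}h\le\tfrac43h . \]
Hence $z^*\pi^\perp z=z^*z-h\le\frac13h$. Since $X$ commutes with $\pi$ and $h\le\pi_+$,
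\[ z^*Xz=hXh+z^*\pi^\perp X\pi^\perp z\ge3\la h-\la h=2\la h . \]
On the other hand $z^*Xz\le\la z^*Bz\le\frac43\la h$. Thus $h=0$. As $r$ and $\pi_+$ both lie below $\pi$, this implies $\tau(\pi_+)\le\tau(\pi-r)$. The same argument for $-X$ gives $\tau(\pi_-)\le\tau(\pi-r)$. Therefore $\tau(\pi)\le8\tau(\pi-T)$, and \eqref{drop} concludes the proof.\fin

\noindent{\bf Proof of Theorem \ref{stop}:} The first inequality follows by taking $e=\bigwedge_nq_n$. For the second, let $A$ be given by Lemma \ref{major} at the level $\la/3$. Lemma \ref{key} with $X=q_{n-1}x_nq_{n-1}$ gives
\[ \tau(q_{n-1}-q_n)\le8\big(\Phi_A(q_{n-1})-\Phi_A(q_n)\big). \]
The sum telescopes, and hence $\tau(1-q_n)\le8\tau(\log(1+A))$.\fin

\begin{rem}\label{sharp}\rm The integral cannot be replaced by $m_x(\la/c)$ for any constant $c$. Let $N=M_n$ with the usual trace, let $(\eta_l)$ be the unit vector basis and $K\ge2$. Put $\xi_k=2\sum_{l\le k}K^{k-l}\eta_l$ and $x_k=\xi_k\xi_k^*$ for $k\le n$. For $\la=1$ the $k$-th step of \eqref{cuc} removes $\eta_k$, so $\tau(1-q_n)=n$. However, $\|\xi_k-K^{k-n}\xi_n\|\le4/K$, and removing $\xi_n$ shows that $m_x(16/K^2)\le1$. Since $\|x_k\|\le16K^{2n}$, the integral in Theorem \ref{stop} is of order $n$ for $K=14$.
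\end{rem}

Using all dyadic levels at once, we obtain a substitute for the running maximum $\max_{l\le n}|x_l|$.

\begin{cor}\label{run} Let $0<p<\infty$ and let $x=(x_n)$ be self-adjoint. For $k\in\zz$ let $q_n^k$ be the projections \eqref{cuc} for $\la=2^k$, and $Q_n^k=\bigwedge_{j\ge k}q_n^j$. Then $Q_n^k$ decreases in $n$, increases in $k$ and satisfies $\|Q_n^kx_lQ_n^k\|\le2^k$ for $l\le n$. Moreover,
\[ \sum_k2^{kp}\sup_n\tau(1-Q_n^k)\le\sum_k2^{kp}\sum_{j\ge k}\sup_n\tau(1-q_n^j)\le c_p\|x\|_{\Lambda_p}^p . \]
If $x$ is adapted to a filtration $(N_n)$, then $Q_n^k\in N_n$.
\end{cor}

\pf Only the last inequality needs an argument. The middle term is at most $c_p\sum_j2^{jp}\sup_n\tau(1-q_n^j)$. Apply Theorem \ref{stop} and $\sum_{2^j\le12s}2^{jp}\le c_ps^p$.\fin

\section{\bf Davis' inequality}

In this section $\tau$ is a state, $(N_n)_{n\ge0}$ is an increasing sequence of von Neumann subalgebras generating $N$, and $E_n$ are the trace preserving conditional expectations. Martingales start at $0$. For an $L_2$-bounded martingale let
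\[ s(x)=\Big(\sum_nE_{n-1}(dx_n^*dx_n)\Big)^{\frac12}. \]
For $p\le1$ the expression $\|s(x)\|_p^p$ is subadditive in $x$, by the embedding into a column space in \cite[section 2]{J}. Let $h_1^c\subset L_1(N)$ be the completion with respect to $\|s(x)\|_1$, let $h_1^r$ be the space of adjoints, and let $h_1^d$ be the space of martingales with $\sum_n\|dx_n\|_1<\infty$. By a theorem of Junge, Mei \cite{JM} and Perrin \cite{Pe},
\begin{equation}\label{perrin}
\Hh_1=h_1^c+h_1^r+h_1^d
\end{equation}
with equivalent norms and absolute constants.

We begin with martingales which can be stopped one step before they become large.

\begin{lemma}\label{pred} Let $0<p\le1$ and let $y$ be a self-adjoint martingale in $L_1(N)$. Let $r_n^k\in N_{n-1}$, $n\ge1$, $k\in\zz$, be projections which decrease in $n$, increase in $k$ and satisfy $\|r_n^ky_nr_n^k\|\le C2^k$. Put $t_k=\sup_n\tau(1-r_n^k)$ and assume $T=\sum_k2^{kp}t_k<\infty$. Then
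\[ dg_n^k=\tfrac12(r_n^k+r_n^{k-1})\,dy_n\,(r_n^k-r_n^{k-1}) \]
defines $L_2$-bounded martingales $g^k$ such that $dy_n=\sum_k(dg_n^k+(dg_n^k)^*)$ in $L_1(N)$ and
\[ \sum_k\|s(g^k)\|_p^p\le8\,C^p\,T . \]
\end{lemma}

\pf The $dg_n^k$ are martingale differences, since the projections belong to $N_{n-1}$. Applying $E_{n-1}$ we get $\|r_n^ky_{n-1}r_n^k\|\le C2^k$. Hence $r_n^kdy_nr_n^k$ tends to $0$ as $k\to-\infty$. It tends to $dy_n$ as $k\to\infty$, so the expansion of $dy_n$ follows from \eqref{split}.

Fix $k$ and write $r_n=r_n^k$, $\la=C2^k$. The operators $r_ndy_nr_n$ and $r_ny_{n-1}r_n$ are orthogonal in $L_2(N)$. Therefore \eqref{comp} gives
\begin{equation}\label{energy}
\begin{split}
\sum_{n\le l}\|r_ndy_nr_n\|_2^2&=\|r_ly_lr_l\|_2^2+\sum_{n<l}\big(\|r_ny_nr_n\|_2^2-\|r_{n+1}y_nr_{n+1}\|_2^2\big)\\
&\le\|r_ly_lr_l\|_2^2+2\la^2\tau(1-r_l).
\end{split}
\end{equation}
With \eqref{comp2} we deduce $\|g^k\|_2^2\le8C^2\sum_{j\le k}4^jt_j$, and thus
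\[ \sum_k2^{k(p-2)}\|g^k\|_2^2\le16\,C^2\,T. \]
The operator $s(g^k)$ is supported by $\bigvee_n(1-r_n^{k-1})$, which has trace $t_{k-1}$. Using H\"older's inequality twice,
\[ \sum_k\|s(g^k)\|_p^p\le\sum_kt_{k-1}^{1-\frac p2}\|g^k\|_2^p\le\Big(\sum_k2^{kp}t_{k-1}\Big)^{1-\frac p2}\big(16C^2T\big)^{\frac p2}\le8C^pT. \]
\fin

The projections of Corollary \ref{run} are only adapted. As in Davis' proof we have to remove the large jumps.

\begin{lemma}\label{dec} Let $x\in\Lambda_1$ be a self-adjoint martingale and $Q_n^k$ as in Corollary \ref{run}. Then $x=y+z$ with self-adjoint martingales $y$, $z$ such that
\[ \sum_n\|dz_n\|_1\le c\,\|x\|_{\Lambda_1}\qquad\mbox{and}\qquad\|Q_{n-1}^k\,dy_n\,Q_{n-1}^k\|\le2^{k+4}\quad\mbox{for all }n,k. \]
\end{lemma}

\pf Put $v_n^j=\frac12(Q_n^j+Q_n^{j-1})dx_n(Q_n^j-Q_n^{j-1})$. Then $\|v_n^j\|\le2^{j+1}$ and $v_n^jQ_n^{j-1}=0$. By \eqref{split} we have $dx_n=2\,{\rm Re}\sum_jv_n^j$, and by Corollary \ref{run} this series converges absolutely in $L_1(N)$. We define
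\[ w_n=2\,{\rm Re}\sum_jv_n^jQ_{n-1}^{j-1}=2\,{\rm Re}\sum_jv_n^j\,(Q_{n-1}^{j-1}-Q_n^{j-1}). \]
The second expression and Corollary \ref{run} show that
\[ \sum_n\|w_n\|_1\le\sum_j2^{j+2}\sum_n\tau(Q_{n-1}^{j-1}-Q_n^{j-1})\le c\,\|x\|_{\Lambda_1}. \]
On the other hand $dx_n-w_n=2\,{\rm Re}\sum_jv_n^j(1-Q_{n-1}^{j-1})$, and $(1-Q_{n-1}^{j-1})Q_{n-1}^k=0$ for $j>k$. Hence
\[ \|Q_{n-1}^k(dx_n-w_n)Q_{n-1}^k\|\le\sum_{j\le k}2^{j+2}=2^{k+3}. \]
The assertion follows with $dz_n=w_n-E_{n-1}(w_n)$ and $dy_n=(dx_n-w_n)-E_{n-1}(dx_n-w_n)$.\fin

The converse direction rests on the following asymmetric Doob inequality. It is due to Hong, Junge and Parcet \cite{HJP} for $p=1$. We include a proof, using the factorization from \cite{CRX}, because we also need $p<1$.

\begin{prop}\label{upper} Let $0<p\le1$ and $\frac1r=\frac1p-\frac14$. Every $L_2$-bounded martingale satisfies $\|x\|_{4,r}\le c_p\|s(x)\|_p$. Moreover, $\|x\|_{4,4/3}\le c\|x\|_{h_1^c}$ for all $x\in h_1^c$.
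\end{prop}

\pf In both cases $x$ is the sum of a rapidly converging series of finite bounded martingales. By \eqref{sum} we may thus assume that $x$ is bounded and of length $L$. Let $\eps>0$ and
\[ \sigma_n=\eps+\sum_{l\le n}E_{l-1}(dx_l^*dx_l),\qquad w_n=\sigma_n^{1-\frac p2}\in N_{n-1}. \]
By operator monotonicity, $\theta_1=w_1$ and $\theta_j=w_j-w_{j-1}$ are positive. Consider the row martingale $Y$ and the column $Z$ in $M_L(N)$ given by
\[ dY_n=\sum_{j\le n}e_{1j}\otimes dx_nw_n^{-1}\theta_j^{\frac12},\qquad Z=\sum_{j\le L}e_{j1}\otimes\theta_j^{\frac12}. \]
Then $Y_nZ=e_{11}\otimes x_n$ and $Z^*Z=e_{11}\otimes w_L$. By \eqref{klein},
\[ \|Y_L\|_2^2=\sum_n\tau\big(\sigma_n^{\frac p2-1}(\sigma_n-\sigma_{n-1})\big)\le\frac2p\,\tau\big(\sigma_L^{\frac p2}\big). \]
Junge's inequality \cite[Theorem 0.2]{J} in $L_2$ provides a factorization $Y_n=ay_nb$ with contractions $y_n$ and $\|a\|_4\|b\|_4\le c\|Y_L\|_2$. For $\frac1q=\frac1p-\frac12$ we obtain
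\[ \|x\|_{4,r}\le\|a\|_4\|b\|_4\|Z\|_q\le c_p\big\|\sigma_L^{\frac12}\big\|_p^{\frac p2}\,\big\|\sigma_L^{\frac12}\big\|_p^{1-\frac p2}. \]
It remains to let $\eps\to0$.\fin

\noindent{\bf Proof of Theorem \ref{davis}:} For self-adjoint $z\in h_1^d$ we have $\pm z_n\le\sum_l|dz_l|$, and hence
\begin{equation}\label{diag}
\|z\|_{2,2}\le\sum_n\|dz_n\|_1 .
\end{equation}
Together with \eqref{perrin}, Proposition \ref{upper} and Lemma \ref{easy} this gives
\[ \|x\|_{\Lambda_1}\le2\|x\|_*\le c\,\|x\|_{\Hh_1}. \]

Conversely, let $x\in\Lambda_1$. We may assume that $x$ is self-adjoint. Let $x=y+z$ and $Q_n^k$ be as in Lemma \ref{dec}. By \eqref{diag} and Lemma \ref{easy} we have $\|y\|_{\Lambda_1}\le c\|x\|_{\Lambda_1}$. Let $\tilde Q_n^k$ be the projections of Corollary \ref{run} for $y$, and
\[ r_n^k=Q_{n-1}^k\wedge\tilde Q_{n-1}^k\in N_{n-1}. \]
Since $y_n=y_{n-1}+dy_n$, we have $\|r_n^ky_nr_n^k\|\le17\cdot2^k$. Moreover, $\sum_k2^k\sup_n\tau(1-r_n^k)\le c\|x\|_{\Lambda_1}$. By Lemma \ref{pred} the series $g=\sum_kg^k$ converges in $h_1^c$, with $\|g\|_{h_1^c}\le c\|x\|_{\Lambda_1}$ and $y=g+g^*$. Now $x=g+g^*+z$ and \eqref{perrin} imply $\|x\|_{\Hh_1}\le c\|x\|_{\Lambda_1}$. The last assertion follows from $\|x\|_{\Lambda_1}\le2\|x\|_{2,2}$.\fin

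\section{\bf The Fefferman--Stein theorem for operator-valued functions}

Let $(M,\tau)$ be semifinite and let $N=L_\infty(\rz^d)\bar\otimes M$ carry the trace $\int\otimes\,\tau$. In this section constants may depend on $d$. A column atom is a product $\alpha\beta$, where $\beta\in L_2(M)$ and $\alpha\in L_2(N)$ is supported in a cube $I$, with
\[ \int\alpha=0,\qquad\|\alpha\|_2\le1,\qquad\|\beta\|_2\le|I|^{-\frac12}. \]
These are the functions $a$ on $I$ of mean zero with $\tau((\int a^*a)^{1/2})\le|I|^{-1/2}$; take for $\beta$ a multiple of $(\int a^*a)^{1/4}$. They satisfy $\|a\|_1\le1$. Their adjoints are the row atoms. The space $\Hh_1(\rz^d;M)$ consists of the sums $\sum_j\la_ja_j$ of atoms of both kinds, with norm $\inf\sum_j|\la_j|$. By Mei's atomic decomposition \cite[Chapter 2]{Me} this agrees with the definition by column and row area functions. We only use the atomic description.

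We need two known inequalities for the Poisson integral, see \cite[Chapter 3]{Me} and \cite{JX2}. They hold for every semifinite $M$:
\begin{equation}\label{mei}
m_{(P_t*g)_t}(\la)\le\frac c\la\|g\|_1,\qquad\big\|(P_t*g(\cdot+v))_{|v|<t}\big\|_{4,4}\le c\|g\|_2 .
\end{equation}
The second reduces to $v=0$ and $g\ge0$, because $P_t(\cdot+v)\le cP_t$.

For $\omega\in\{0,\frac13\}^d$ the cubes $2^{-n}([0,1)^d+l+(-1)^n\omega)$, $n\in\zz$, $l\in\zz^d$, form a nested dyadic grid. For a cube $Q$ of side $\ell=\ell(Q)$ we put
\[ \hat Q={\rm int}(Q)\times(\ell/2,4\ell),\qquad\delta_Q(z)={\rm dist}(z,\partial\hat Q)/\ell\quad(z\in\hat Q). \]
In each coordinate and at each scale the end points of the two shifts are at least $\ell/3$ apart. Hence for every point $z=(y,t)$ of the upper half space there is a cube $S$ in one of the $2^d$ grids such that
\begin{equation}\label{third}
\ell(S)\le t<2\ell(S),\qquad z\in\hat S,\qquad\delta_S(z)\ge\tfrac16 .
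\end{equation}

In the next two results $f\in L_1(N)$ is self-adjoint, $u(y,t)=u_t(y)=P_t*f(y)$, and
\[ K=\|(u_t)_{t>0}\|_{\Lambda_1}\in(0,\infty). \]
The hypothesis only controls $u$ on vertical lines, whereas we want to stop on whole boxes. We therefore cut off the largest values first. At such values $u$ is almost constant on a ball, so the determinant drops on a set of definite measure. The weight $\delta_Q$ plays the same role as in the classical proof of the mean value inequality for small powers of a harmonic function \cite{FS}.

\begin{prop}\label{radial} For each of the grids there are projections $\pi_S^k\in M$, indexed by its cubes and by $k\in\zz$, such that
\[ \sum_k2^k\sum_S|S|\,\tau(\pi_S^k)\le cK \]
and the following holds. If $Q$ is a cube of the grid and $q\in M$ is a projection orthogonal to all $\pi_S^k$ with $S\supset Q$, then $\|qu(z)q\|\le2^k\delta_Q(z)^{-2d}$ for $z\in\hat Q$.
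\end{prop}

\pf We first reduce to cubes of bounded size. Write $f=g+h$, where $\|h\|_1$ is small and $g$ is a simple function with values in $M\cap L_1(M)$. Then $\|P_t*g\|\to0$ as $t\to\infty$. So \eqref{mei} shows that $m_{(u_t)_{t>T}}(\la)\to0$ as $T\to\infty$, for every $\la$. By dominated convergence there are powers of two $T_1<T_2<\cdots$ with $\|(u_t)_{t>T_n}\|_{\Lambda_1}\le2^{-n}K$. Put $T_0=0$. The boxes $\hat Q$ with $T_n<\ell(Q)\le T_{n+1}$ only involve $t>T_n$. We treat each of these ranges separately and add the estimates. The argument is the same in each range, so we consider the cubes with $\ell(Q)\le T_1$.

Fix $\la=2^k$. For $j\ge0$ let $A_j$ be the operator of Lemma \ref{major} for the family $(u_t)$ at the level $2^j\la/12$. Enumerate the cubes so that each one follows its ancestors. We start with $e=1\in N$ and decrease $e$ in steps. When we reach $Q$, we have $1_Qe=1_Q\otimes q$ for a projection $q\in M$. We then decrease $q$ finitely many times, leaving $e$ unchanged outside $Q$, and define $\pi_Q^k$ as the total projection removed from $q$. We write $\delta=\delta_Q$ and $\ell=\ell(Q)$.

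The $L_1(M)$-valued function $u$ is real analytic. On the closure of $\hat Q$ it is therefore of the form $\sum_nh_n(z)a_n$, with real functions $|h_n|\le1$ and self-adjoint $a_n$ satisfying $\sum_n\|a_n\|_1<\infty$. Thus $\pm u(z)\le a=\sum_n|a_n|$ on $\hat Q$. We first replace $q$ by $q\wedge1_{[0,R]}(a)$. We take $R$ so large that these preliminary steps, over all $Q$, $k$ and all ranges, contribute at most $K$ to the sum in the assertion. Now $quq$ is bounded on $\hat Q$, and hence
\[ \|qu(z)q\|\le2^{i}\la\,\delta(z)^{-2d}\qquad(z\in\hat Q)\leqno(B_i) \]
holds for some $i$. We show how to pass from $(B_{i+1})$ to $(B_i)$ for $i\ge0$. We stop when $(B_0)$ is reached.

Let $\theta(z)=2^i\la\delta(z)^{-2d}$. By $(B_{i+1})$ and the interior gradient estimate for harmonic functions there is a $\kappa=\kappa(d)\in(0,\frac12)$ such that $|z'-z|<\kappa\delta(z)\ell$ implies
\begin{equation}\label{osc}
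\|q(u(z')-u(z))q\|\le\tfrac1{12}\theta(z),\qquad\theta(z)\le\tfrac32\theta(z').
\end{equation}
This remains true when $q$ decreases. As $quq$ is bounded, the set where $(B_i)$ fails is relatively compact in $\hat Q$. We cover it by finitely many balls $B(z,\kappa\delta(z)\ell)$. For each centre $z$ in turn we replace $q$ by $q-\pi$, where
\[ \pi=1_{(\theta(z)/2,\,\infty)}(|qu(z)q|). \]
Afterwards $\|qu(z')q\|\le\frac7{12}\theta(z)\le\theta(z')$ on the ball. Hence $(B_i)$ holds at the end.

It remains to estimate one such step. Let $z=(y,t)$, let $U\subset Q$ be the ball of radius $\kappa\delta(z)\ell$ around $y$, and define $j\ge0$ by $2^j\le\delta(z)^{-2d}<2^{j+1}$. Then $|Q|\le c2^{j/2}|U|$ and $2^j\la\le\theta(z)$. Put $\tilde q=1_U\otimes q$ and $X=1_U\otimes qu(z)q$. By \eqref{osc} and the choice of $A_j$,
\[ \pm X\le\tfrac1{12}\theta(z)\,\tilde q\pm\tilde qu_t\tilde q\le\tfrac16\theta(z)\,\tilde q(1+A_j)\tilde q . \]
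Lemma \ref{key} gives $|U|\tau(\pi)\le8\big(\Phi_{A_j}(\tilde q)-\Phi_{A_j}(\tilde q-1_U\otimes\pi)\big)$. The function $\Phi_{A_j}$ is increasing, and it is additive with respect to the central projections $1_U$ and $1-1_U$. If $e$ and $e'$ are the projections before and after the step, we get
\[ |Q|\,\tau(\pi)\le c\,2^{j/2}\big(\Phi_{A_j}(e)-\Phi_{A_j}(e')\big). \]
For fixed $j$ these differences add up to at most $\Phi_{A_j}(1)$. With $m=m_{(u_t)}$, the contribution of all steps and all $k$ is therefore at most
\[ c\sum_k2^k\sum_{j\ge0}2^{j/2}\int_{2^{j+k}/48}^\infty m(s)\frac{ds}s\le c\sum_{j\ge0}2^{-j/2}\int_0^\infty m(s)\,ds\le cK. \]
\fin

From now on $Q$ denotes a cube of the standard grid and $W_Q=Q\times(\ell(Q)/2,\ell(Q)]$. We define
\[ r_Q^k=1-\bigvee\big\{\pi_S^j:\ j\ge k,\ S\mbox{ in one of the grids},\ Q\subset17S\big\}. \]
These projections increase with $k$ and with $Q$. Let $z\in3Q\times[\ell(Q)/4,2\ell(Q)]$ and choose $S$ as in \eqref{third}. Then $Q\subset17S'$ for all $S'\supset S$, so Proposition \ref{radial} gives $\|r_Q^ku(z)r_Q^k\|\le6^{2d}2^k$. By the gradient estimate,
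\begin{equation}\label{bd}
\|r_Q^k\,u\,r_Q^k\|\le c2^k\quad\mbox{and}\quad\|r_Q^k\,t\partial_iu\,r_Q^k\|\le c2^k\qquad\mbox{on }\overline{W_Q}
\end{equation}
for all $d+1$ partial derivatives. Put
\[ t_k=\sup_\ell\sum_{\ell(Q)=\ell}|Q|\,\tau(1-r_Q^k)\le17^d\sum_{j\ge k}\sum_S|S|\tau(\pi_S^j). \]
Then $\sum_k2^kt_k\le cK$. For a standard cube $S$ with parent $\tilde S$ let $b_S^k=r_{\tilde S}^k-r_S^k$. Since $\tau(1-r_S^k)\le t_k/|S|$ tends to $0$ along the ancestors of a cube, we have
\begin{equation}\label{bs}
1-r_Q^k=\sum_{S\supset Q}b_S^k,\qquad\sum_S|S|\,\tau(b_S^k)=t_k .
\end{equation}
Here and below $S$ runs through the standard cubes. The next lemma replaces \eqref{energy}.

\begin{lemma}\label{green} For all $k\in\zz$,
\[ D_k:=\sum_Q\int_{W_Q}\sum_i\|r_Q^k\,\partial_iu\,r_Q^k\|_2^2\ t\,dy\,dt\le c\sum_{j\le k}4^jt_j . \]
\end{lemma}

\pf We drop the index $k$. Near $\overline{W_Q}$ the function $r_Qur_Q$ is harmonic in $L_1(M)$ and bounded in $M$, hence harmonic in $L_2(M)$. For a projection $r\le r_Q$ consider on $\overline{W_Q}$ the vector field
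\[ V_r=2\,[u,t\nabla u]_r-[u,u]_r\,\nabla t . \]
Its divergence is $2t\sum_i\|r\,\partial_iu\,r\|_2^2$. We apply the divergence theorem to $V_{r_Q}$ on each $W_Q$ contained in the strip $2^{-n}<t\le2^n$. By \eqref{comp2} and \eqref{bd}, for every $\ell$,
\[ \sum_{\ell(Q)=\ell}|Q|\sup_{W_Q}|V_{r_Q}|\le c\sum_{j<k}4^jt_j . \]
Thus the sum of the boundary integrals converges absolutely, and the top and bottom of the strip contribute at most $c\sum_{j<k}4^jt_j$.

On a face shared by $W_Q$ and $W_{Q'}$ only the difference $V_{r_Q}-V_{r_{Q'}}$ remains. We compare both fields with $V_r$ for $r=r_Q\wedge r_{Q'}$. By \eqref{bs},
\[ r=r_Q\wedge\Big(1-\sum_{S\supset Q',\,S\not\supset Q}b_S\Big),\qquad\mbox{so}\qquad\tau(r_Q-r)\le\sum_{S\supset Q',\,S\not\supset Q}\tau(b_S), \]
and symmetrically for $r_{Q'}-r$. Hence \eqref{comp} and \eqref{bd} give
\[ |V_{r_Q}-V_{r_{Q'}}|\le c\,4^k\sum\big\{\tau(b_S):\ S\mbox{ contains exactly one of }Q,Q'\big\}. \]
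The faces for which a given $S$ occurs here lie on the boundary of the box $T_S=S\times(0,\ell(S)]$. Their total area is at most $(2d+1)|S|$. So the interior faces contribute at most $c4^k\sum_S|S|\tau(b_S)=c4^kt_k$. Now let $n\to\infty$.\fin

\noindent{\bf Proof of Theorem \ref{fs}:} We first show $\|f\|_{\Hh_1}\le cK$, and we may assume that $f$ is self-adjoint. We use Calder\'on's reproducing formula as in \cite{Ca}. Let $\psi$ be a smooth real radial function of mean zero, supported in the unit ball and normalized by
\[ -\int_0^\infty\hat\psi(t\xi)\,2\pi|\xi|\,e^{-2\pi t|\xi|}\,dt=1\qquad(\xi\ne0). \]
For $L_2(M)$-valued functions on the half space let $\|G\|_2$ be the norm with respect to $dy\,dt/t$. By Plancherel's theorem $\Psi(G)=\int_0^\infty\psi_t*G(\cdot,t)\,dt/t$ satisfies $\|\Psi(G)\|_2\le c\|G\|_2$.

Let $F=t\partial_tu$ and define
\[ F_k=\tfrac12(r_Q^k+r_Q^{k-1})F(r_Q^k-r_Q^{k-1})\ \mbox{ on }W_Q,\qquad F_{k,S}=1_{T_S}F_k\,b_S^{k-1}. \]
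By \eqref{split}, \eqref{bd} and \eqref{bs},
\[ F=2\,{\rm Re}\sum_{k,S}F_{k,S},\qquad\sum_S\|F_{k,S}\|_2^2=\|F_k\|_2^2\le D_k . \]
The function $\Psi(F_{k,S})=\Psi(F_{k,S})b_S^{k-1}$ is supported in $3S$ and has mean zero. Thus it is a column atom multiplied by $\la_{k,S}=c\,(|S|\tau(b_S^{k-1}))^{1/2}\|F_{k,S}\|_2$. By Lemma \ref{green},
\[ \sum_{k,S}\la_{k,S}\le c\sum_kt_{k-1}^{\frac12}D_k^{\frac12}\le c\Big(\sum_k2^kt_{k-1}\Big)^{\frac12}\Big(\sum_k2^{-k}D_k\Big)^{\frac12}\le cK. \]
So $\tilde f=2\,{\rm Re}\sum_{k,S}\Psi(F_{k,S})$ has $\Hh_1$-norm at most $cK$.

To see that $\tilde f=f$, let $\chi_n$ be the indicator function of $\{1/n<t<n\}$. The $L_1$-norm of $\chi_nF_{k,S}$ is at most $c(\log n)^{1/2}\la_{k,S}$. Hence
\[ \int_{1/n}^n\psi_t*F(\cdot,t)\frac{dt}t=2\,{\rm Re}\sum_{k,S}\Psi(\chi_nF_{k,S}). \]
By dominated convergence the right hand side tends to $\tilde f$ in $L_1(N)$. By the choice of $\psi$ the Fourier transform of the left hand side tends to $\hat f(\xi)$ for $\xi\neq0$. Thus $\tilde f=f$.

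The radial family is part of the non-tangential one. It remains to bound the latter for $f=\sum_j\la_j\alpha_j\beta_j$, where $\la_j\ge0$, $\sum_j\la_j=1$ and $a_j=\alpha_j\beta_j$ is a column atom on a cube $I_j$ with centre $y_j$. Consider in $L_2(B(\ell_2)\bar\otimes N)$ the elements
\[ Y=\sum_j\la_j^{\frac12}e_{1j}\otimes\alpha_j,\qquad Z=\sum_j\la_j^{\frac12}e_{j1}\otimes1_{2I_j}\beta_j , \]
of norm at most $1$ and $2^{d/2}$. Then
\[ P_t*f(\cdot+v)=(P_t*Y)(\cdot+v)\,Z+\sum_j\la_j1_{\rz^d\setminus2I_j}\,P_t*a_j(\cdot+v). \]
By \eqref{mei} and H\"older's inequality the first family has $\|\cdot\|_{4,4/3}\le c$. For $y\notin2I_j$, $y'\in I_j$ and $|v|<t$ we have
\[ |P_t(y+v-y')-P_t(y+v-y_j)|\le c\,\ell(I_j)\,|y-y_j|^{-d-1}. \]
Since $a_j$ has mean zero, the real and imaginary parts of the second family lie between $-a$ and $a$, where
\[ a(y)=c\sum_j\la_j1_{\rz^d\setminus2I_j}(y)\,\frac{\ell(I_j)}{|y-y_j|^{d+1}}\int\big(|{\rm Re}\,a_j|+|{\rm Im}\,a_j|\big). \]
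As $\|a\|_1\le c$, Lemma \ref{easy} completes the proof.\fin

\section{\bf Applications}

We return to the setting of section 3. The filtration is called regular if there is a constant $R$ such that $a\le R\,E_{n-1}(a)$ for all $n$ and all positive $a\in N_n$. Examples are dyadic operator-valued martingales, Clifford martingales and the filtration $(M_2^{\otimes n})$ of the hyperfinite factor. Even for commutative martingales, Davis' theorem does not extend to $p<1$ without an assumption of this kind.

In a regular filtration, stopping times can be made predictable. Indeed, let $\pi\in N_n$ be a projection and let $\bar\pi\in N_{n-1}$ be the support of $a=E_{n-1}(\pi)$. Then
\begin{equation}\label{reg}
\pi\le\bar\pi,\qquad\tau(\bar\pi)\le R\,\tau(\pi).
\end{equation}
The first inequality follows from $\pi\le Ra$. For the second, $b=(a+\eps)^{-\frac12}\pi(a+\eps)^{-\frac12}$ satisfies $E_{n-1}(b)\le1$, hence $b\le R$. Its support is equivalent to $\pi$. Thus $\tau(a(a+\eps)^{-1})=\tau(b)\le R\tau(\pi)$, and we let $\eps\to0$.

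\begin{cor} Let $0<p\le1$ and let the filtration be regular. For every $L_2$-bounded martingale $x$,
\[ \|x\|_{\Lambda_p}\ \sim\ \inf_{x=y+z}\ \|s(y)\|_p+\|s(z^*)\|_p , \]
where $y$ and $z$ are $L_2$-bounded martingales. The constants depend only on $p$ and $R$.
\end{cor}

\pf Proposition \ref{upper} and Lemma \ref{easy} bound the left hand side by the right hand side. For the converse let $x$ be self-adjoint, $q_n^j$ as in Corollary \ref{run} and $\pi_n^j=q_{n-1}^j-q_n^j$. The projections
\[ r_n^k=1-\bigvee\{\bar\pi_l^j:\ l\le n,\ j\ge k\}\in N_{n-1} \]
lie below $q_n^k$. By \eqref{reg} and Corollary \ref{run} they satisfy the assumptions of Lemma \ref{pred} with $C=1$ and $T\le c_pR\|x\|_{\Lambda_p}^p$. The martingales $g^k$ are mutually orthogonal with $\sum_k\|g^k\|_2^2\le\|x\|_2^2$. Hence $g=\sum_kg^k$ converges in $L_2(N)$, $x=g+g^*$ and $\|s(g)\|_p^p\le8T$.\fin

A regular commutative martingale converges almost everywhere on the set where it is bounded. Theorem \ref{stop} gives a result in this direction which requires no bound in $L_1$.

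\begin{cor} Let the filtration be regular and let $x$ be a martingale in $L_1(N)$ with $\int_1^\infty m_x(s)\,ds/s<\infty$. Then for every $\eps>0$ there is a projection $e$ with $\tau(e^\perp)<\eps$ such that $(ex_ne)$ converges in operator norm.
\end{cor}

\pf We may assume that $x$ is self-adjoint. Let $q_n$ be given by \eqref{cuc}, $\pi_n=q_{n-1}-q_n$, $r_n=1-\bigvee_{l\le n}\bar\pi_l$ and $r=\bigwedge_nr_n$. By \eqref{reg} and Theorem \ref{stop}, $\tau(r^\perp)<\eps/2$ for large $\la$. By the computation \eqref{energy}, the martingale $y_n=\sum_{l\le n}r_ldx_lr_l$ is bounded in $L_2(N)$. By Cuculescu's convergence theorem \cite{Cu} there is a projection $f$ with $\tau(f^\perp)<\eps/2$ such that $(fy_nf)$ converges in norm. Since $rx_nr=ry_nr$, we can take $e=r\wedge f$.\fin

Finally we dualize Theorem \ref{davis}. Let $BMO$ be the dual of $\Hh_1$ as described in \cite{PX}. For commutative martingales the following representation is due to Garsia \cite{Ga}. It says that every element of $BMO$ is obtained from bounded data by the map in the dual Doob inequality of \cite{J}.

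\begin{cor} Let $b\in N_L$ be self-adjoint with $E_0(b)=0$. Then there are positive elements $y_n^+,y_n^-\in N$ such that
\[ b=\sum_{n=0}^LE_n(y_n^+-y_n^-),\qquad\Big\|\sum_{n=0}^L(y_n^++y_n^-)\Big\|\le c\,\|b\|_{BMO}. \]
The constant $c$ is absolute.
\end{cor}

\pf On the real vector space of tuples $(x_n^+,x_n^-)_{0\le n\le L}$ of self-adjoint elements of $L_1(N)$ consider the sublinear functional
\[ \rho=\inf\{\tau(a):\ a\ge0,\ a\ge x_n^+,\ a\ge x_n^-\mbox{ for all }n\}. \]
If $x\in L_1(N)$ is self-adjoint and $\pm E_n(x)\le a$ for $n\le L$, then Theorem \ref{davis} gives
\[ \tau(xb)=\tau\big((E_L(x)-E_0(x))\,b\big)\le c\,\|b\|_{BMO}\,\tau(a). \]
Thus the linear functional $(E_n(x),-E_n(x))_n\mapsto\tau(xb)$ is dominated by $c\|b\|_{BMO}\,\rho$. By the Hahn--Banach theorem it extends to all tuples with the same bound. The extension is continuous, hence given by self-adjoint elements $y_n^\pm\in N$. These are positive, because $\rho$ vanishes on tuples of negative elements. Testing on constant positive tuples gives the norm estimate, and testing on the tuples $(E_n(x),-E_n(x))_n$ gives the formula for $b$.\fin

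\noindent 2020 Mathematics Subject Classification: 46L53, 46L52, 60G42, 42B30.\newline
Key-words: Non-commutative martingales, Davis' inequality, stopping times, Hardy spaces

\end{document}
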